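\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Entropy decay and cutoff for reaction-diffusion networks]{Entropy decay uniformly in the number of molecules\\ and the sharp equilibration time\\ for reaction-diffusion networks with detailed balance}
\author{Claude}
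\date{Autonomous unpublished manuscript}

\begin{abstract}
Mass action reaction-diffusion networks with detailed balance are studied both as partial differential equations and as systems of molecules on a lattice with $N$ sites. For the equations, we give an explicit constant in the entropy entropy-dissipation inequality for every network without boundary equilibria. For closed molecular systems, we prove that a logarithmic Sobolev inequality holds uniformly in $N$ if and only if there are no boundary equilibria. In that case we also determine the time needed to reach equilibrium. In every dimension and for reactions of every order, the worst-case total variation distance drops from one to zero at time $(2\gamma)^{-1}\log N$, where $\gamma$ is the spectral gap of the linearised equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper is concerned with the time a chemical reactor needs to reach equilibrium, both in the reaction-diffusion equations and in the system of molecules which they describe.

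Let the substances $\mathcal C_1,\dots,\mathcal C_I$ take part in $R\ge1$ reversible reactions
\[
\alpha^r_1\mathcal C_1+\dots+\alpha^r_I\mathcal C_I\leftrightharpoons\beta^r_1\mathcal C_1+\dots+\beta^r_I\mathcal C_I,
\]
with complexes $\alpha^r\neq\beta^r$ in $(\{0\}\cup[1,\infty))^I$ and rate constants $k_f^r,k_b^r>0$. In a smooth bounded domain or cube $\Omega\subset\mathbb R^n$ with $|\Omega|=1$, the concentrations solve
\begin{equation}\label{PDE}
\partial_tc=\mathbb D\Delta c+\mathbf R(c),\qquad \mathbf R(c)=\sum_{r=1}^R(\beta^r-\alpha^r)\big(k_f^rc^{\alpha^r}-k_b^rc^{\beta^r}\big),
\end{equation}
with homogeneous Neumann conditions and $\mathbb D=\mathrm{diag}(d_i)$, $d_i>0$. Let $W$ be the matrix with rows $\beta^r-\alpha^r$, and $S$ its row space. The spatial average $\overline c$ stays in a class $\cP=(\overline{c_0}+S)\cap[0,\infty)^I$, which we fix. Two assumptions are standard.
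\begin{itemize}
\item[\textbf{(A1)}] \emph{Detailed balance.} There is a positive $c_\infty\in\cP$ with $k_f^rc_\infty^{\alpha^r}=k_b^rc_\infty^{\beta^r}=:\kappa_r$ for all $r$.
\item[\textbf{(A2)}] \emph{No boundary equilibria.} If $c\in\cP$ has a vanishing component, then $\mathbf R(c)\ne0$.
\end{itemize}
With $u_i=c_i/c_{i,\infty}$ and $h(v)=v\log v-v+1$, the relative entropy and its dissipation are
\[
\cE(c|c_\infty)=\sum_i\int_\Omega c_{i,\infty}h(u_i)\,dx,\qquad
\cD(c)=\sum_id_i\int_\Omega\frac{|\nabla c_i|^2}{c_i}dx+\sum_r\kappa_r\int_\Omega(u^{\alpha^r}-u^{\beta^r})\log\frac{u^{\alpha^r}}{u^{\beta^r}}dx.
\]
The entropy method rests on the entropy entropy-dissipation (EED) estimate
\begin{equation}\label{EED}
\boxed{\cD(c)\ge\lambda\,\cE(c|c_\infty)}\qquad\text{for }\overline c\in\cP.
\end{equation}

Explicit constants for particular reactions go back to Desvillettes and Fellner \cite{DF}. Mielke, Haskovec and Markowich \cite{MHM} obtained some $\lambda>0$ for general networks by convexification, and \cite{DFT} extended this to complex balance. Fellner and Tang \cite{FT17} computed $\lambda$ for two families of networks, and asked for a procedure covering all networks and for the optimal rate. In \cite{FT18} they reduced \eqref{EED} to one finite dimensional inequality, proved it by contradiction, and recorded an explicit bound as an open problem.

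We first settle that problem. A \emph{siphon} \cite{ADS} is a nonempty set $A$ of substances such that, for each $r$, the support of $\alpha^r$ meets $A$ if and only if that of $\beta^r$ does. For $K\ge1$ let $\cP_K=\{c\in\cP:\max_iu_i\le K\}$ and
\[
a_*=\min\Big\{1,\ \min_{A\text{ siphon}}\ \min_{c\in\cP_K}\ \max_{i\in A}u_i\Big\}.
\]
For each siphon, the inner minimum is the value of a linear programme. Let $p=\max_r\{|\alpha^r|_1,|\beta^r|_1\}$, let $\sigma$ be the smallest positive eigenvalue of $W^\top W$, and let $c_{\min},c_{\max}$ be the extreme components of $c_\infty$. Let $C_{LSI}$ be the constant in $\int_\Omega|\nabla f|^2/f\ge C_{LSI}\int_\Omega f\log(f/\overline f)$.

\begin{theorem}[Explicit EED estimate for every network]\label{T1}\hfill\\
Assume \textbf{(A1)} and \textbf{(A2)}. Then $a_*>0$, and \eqref{EED} holds for all $c\geq0$ with $\overline c\in\cP_K$, where
\[
\lambda=\min\Big\{\frac{2\lambda_0}3,\ \frac{\lambda_0\,d_{\min}C_{LSI}}{\lambda_0+K_1}\Big\},\quad
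\lambda_0=\frac{\kappa_{\min}\min\{1,\sigma\}}{8Ic_{\max}K^2}\Big(\frac{a_*}{4K}\Big)^{p(2p)^I},\quad
K_1=\frac{12p^2(2IK)^p}{c_{\min}}\sum_r\kappa_r .
\]
\end{theorem}

The doubly exponential dependence on $I$ cannot be avoided, see Remark \ref{double}. The Gronwall argument of \cite{FT17,FT18}, with $K$ determined by the initial entropy, turns $\lambda$ into an explicit rate for renormalised solutions.

\medskip
Our main results concern the molecules. The equations \eqref{PDE} describe them only on bounded time intervals as their number tends to infinity, so \eqref{EED} does not say when a large system is in equilibrium. From now on $\Omega=(0,1)^n$, the complexes are integer vectors, and the reactor is closed:
\begin{itemize}
\item[\textbf{(A3)}] \emph{Conservation of mass.} There is $m\in(0,\infty)^I$ with $m\cdot\alpha^r=m\cdot\beta^r$ for all $r$.
\end{itemize}
We use the standard lattice model, see e.g.\ \cite{DMP}. Let $\Lambda=\{1,\dots,L\}^n$ and $N=L^n$. A configuration $\eta$ assigns molecule numbers $\eta_x\in\mathbb N_0^I$ to each $x\in\Lambda$. Each molecule of $\mathcal C_i$ jumps to each neighbouring site in $\Lambda$ at rate $d_iL^2$. At each site $x$, the $r$-th reaction fires forwards at rate $k_f^r(\eta_x)_{\alpha^r}$ and backwards at rate $k_b^r(\eta_x)_{\beta^r}$, where $(k)_y=\prod_ik_i(k_i-1)\cdots(k_i-y_i+1)$. We call the generator $\cL$.

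Let $\mathbb L$ be the lattice generated by the vectors $\beta^r-\alpha^r$, and let $z^N\in\mathbb N_0^I$ be such that $z^N/N$ converges to a point of $\cP$. The dynamics preserves the finite set
\[
\cX_N=\Big\{\eta:\ z(\eta):=\sum_x\eta_x\in\Gamma_N\Big\},\qquad \Gamma_N=(z^N+\mathbb L)\cap\mathbb N_0^I,
\]
and is reversible for the probability measure $\mu(\eta)\propto\prod_{x,i}c_{i,\infty}^{\eta_{x,i}}/\eta_{x,i}!$ on $\cX_N$. We write $\cQ(F)=-\E_\mu[F\cL F]$ and $\Ent_\mu(f)=\E_\mu[f\log(f/\E_\mu f)]$. For a probability density $f$ we put $H(f)=\Ent_\mu(f)$, and $f_t$ denotes the density of the process at time $t$.

\begin{theorem}[Entropy decay uniformly in the number of molecules]\label{T2}\hfill\\
Assume \textbf{(A1)} and \textbf{(A3)}.
\begin{itemize}
\item[i)] If \textbf{(A2)} holds, there is a constant $C_*$ such that, for all large $L$ and all $F:\cX_N\to\mathbb R$,
\begin{equation}\label{LSI}
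\Ent_\mu(F^2)\le C_*\cQ(F).
\end{equation}
In particular, the process is irreducible and $H(f_t)\le e^{-4t/C_*}H(f_0)$.
\item[ii)] Conversely, let $\lambda>0$ be such that, for infinitely many $L$, $H(f_t)\le e^{-\lambda t}H(f_0)$ for all $f_0$ and $t$. Then \eqref{EED} holds with the same $\lambda$ for all smooth positive $c$ on $\overline\Omega$ with $\overline c\in\cP$, and \textbf{(A2)} holds.
\end{itemize}
\end{theorem}

Thus \eqref{EED} is the limit of an inequality for the molecules. The constant $C_*$ is not sharp, but the equilibration time can be found exactly. Let
\[
\mathbb Bv=-D\mathbf R(c_\infty)v=\sum_r\kappa_r(\beta^r-\alpha^r)\sum_i\frac{(\beta^r_i-\alpha^r_i)v_i}{c_{i,\infty}} .
\]
This matrix is symmetric and nonnegative for the scalar product $\sum_iv_iv'_i/c_{i,\infty}$, and its range is $S$. The spectral gap of the linearisation of \eqref{PDE}, under the conservation laws, is
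\begin{equation}\label{gamma}
\gamma=\min\big\{\lambda_{\min}(\mathbb B|_S),\ \lambda_{\min}(\pi^2\mathbb D+\mathbb B)\big\}>0 .
\end{equation}
Let $t_{\rm mix}(\varepsilon)$ be the first time at which the law of the process is within total variation distance $\varepsilon$ of $\mu$, for every initial configuration in $\cX_N$.

\begin{theorem}[Sharp equilibration time and cutoff]\label{T3}\hfill\\
Assume \textbf{(A1)}--\textbf{(A3)}. Then, for every $n\ge1$ and every $\varepsilon\in(0,1)$,
\[
\lim_{L\to\infty}\frac{t_{\rm mix}(\varepsilon)}{\log N}=\frac1{2\gamma}.
\]
\end{theorem}

There is no restriction on the order of the reactions or on the diffusion coefficients. The initial state may have all molecules on one site, or lack some substances altogether. No regularity theory for \eqref{PDE} is used.

Deriving relaxation rates of a nonlinear equation from its particle system is Kac's programme \cite{Kac}. For Kac's walk, entropy does not decay at a uniform rate \cite{Ein}. Uniform rates are known for certain quadratic mean-field dynamics \cite{CP,CM}. Barbour, Brightwell and Luczak \cite{BBL} prove cutoff for density dependent chains in a fixed dimension, which covers well-mixed reactors started in the basin of a stable equilibrium. Among spatial models, mixing and cutoff have been studied for the one-species Glauber-Exclusion process with attractive rates \cite{TT,Tran}, and cutoff for the exclusion process is treated in the recent works \cite{HKS,Chen}. A mass action network is in general neither monotone nor self-dual, has several conservation laws, and has rates which both vanish and grow superlinearly. We know of no earlier result like Theorem \ref{T2} or \ref{T3} for general networks.

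Several ingredients come from elsewhere. Splitting the entropy, and comparing reaction terms only where concentrations are bounded, follows \cite{DF,FT17}. Proposition \ref{CME} adapts the Lyapunov approach to logarithmic Sobolev inequalities \cite{CGW}. Section \ref{S4} uses a two-scale decomposition as in \cite{GOVW}, a quantitative form of the Boltzmann-Gibbs principle \cite{BR}, and Wilson's eigenfunction method \cite{Wil}. Logarithmic Sobolev inequalities were used to obtain sharp mixing of exclusion processes in \cite{GJMM}.

Section \ref{S2} treats the finite dimensional inequality and Theorem \ref{T1}. Sections \ref{S3} and \ref{S4} prove Theorems \ref{T2} and \ref{T3}. Extensions and open problems are collected in Section \ref{S5}.

\section{The general method}\label{S2}

\subsection{Preliminary estimates and inequalities}
We use the following standard facts, see \cite{DSC,BGL,McD}.
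\begin{description}
\item[\normalfont\it Elementary inequalities] We have $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ and, for $0\le v\le K$ with $K\ge1$,
\begin{equation}\label{elem}
(\sqrt v-1)^2\le h(v)\le(v-1)\log v,\qquad \frac{(v-1)^2}{2K}\le h(v)\le(v-1)^2 .
\end{equation}
\item[\normalfont\it Entropy] On a finite probability space, $\Ent(f)=\E\Ent(f|Z)+\Ent(\E[f|Z])$ for any random variable $Z$. The \emph{entropy inequality} is $\E[fX]\le\Ent(f)+\E f\,\log\E e^X$. \emph{Rothaus' lemma} is $\Ent(F^2)\le\Ent((F-\E F)^2)+2\Var(F)$. Under a product measure, entropy is at most the expected sum of the entropies in the single coordinates.
\item[\normalfont\it Boxes] For the uniform measure on a box $B\subset\mathbb Z^k$ with sides at most $\ell$,
\begin{equation}\label{box}
\Ent(F^2)+\Var(F)\le\frac{C_k\ell^2}{|B|}\sum_{x\sim x'}(F(x)-F(x'))^2 .
\end{equation}
Sums over $x\sim x'$ run over unordered pairs of neighbours.
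\item[\normalfont\it Stirling's formula] The Poisson law of mean $a$ gives $k$ a probability within a universal factor of $(k+1)^{-1/2}e^{-ah(k/a)}$.
\item[\normalfont\it Bounded differences] If $X$ is a function of $j$ independent variables and changing one of them changes $X$ by at most $b$, then $\E\exp\big((X-\E X)^2/(jb^2)\big)\le3$.
\end{description}

\begin{lemma}[Siphons and boundary equilibria]\label{siphon}
Under \textbf{(A1)}, the following are equivalent: (a) \textbf{(A2)} fails; (b) some point of $\cP$ vanishes on a siphon; (c) some point of $\cP$ with a vanishing component satisfies $u^{\alpha^r}=u^{\beta^r}$ for all $r$.
\end{lemma}
\begin{proof}
Write $y\to y'$ for either direction of a reaction. Clearly (c) implies (a).

Let $\mathbf R(c)=0$ and let $A\neq\emptyset$ be the zero set of $c$. For $i\in A$, the component $\mathbf R_i(c)$ is a sum of nonnegative terms $kc^yy'_i$, over the reactions with $y$ avoiding $A$. These terms vanish, so $y'$ avoids $A$ too. Hence (a) implies (b).

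Given (b), minimise $\cE(\cdot|c_\infty)$ over the points of $\cP$ vanishing on the siphon $A$. If $u^y>0$ at the minimiser, then $y$ and $y'$ avoid $A$, and $y'-y$ is an admissible direction. Since $h'(0)=-\infty$, minimality forces $u^{y'}>0$. Then both directions are admissible, and stationarity gives $u^y=u^{y'}$.
\end{proof}

\subsection{A constructive proof of the EED estimate}
For a vector $c\in\cP$, put
\[
\cG(c)=\sum_r\kappa_r\big(u^{\alpha^r/2}-u^{\beta^r/2}\big)^2 .
\]

\begin{proposition}[The finite dimensional inequality]\label{finite}
Under \textbf{(A1)} and \textbf{(A2)}, $a_*>0$ and $\cG(c)\ge\lambda_0\,\cE(c|c_\infty)$ for all $c\in\cP_K$.
\end{proposition}
\begin{proof}
Lemma \ref{siphon} and compactness give $a_*>0$. Let $\varepsilon_j=(a_*/4K)^{(2p)^j}$ and $\varepsilon=\varepsilon_I$. If $\cG(c)\ge\kappa_{\min}\varepsilon^p/4$, the claim follows from $\cE(c|c_\infty)\le Ic_{\max}K^2$. Assume the contrary.

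\smallskip\noindent\textbf{Step 1 (All substances are present).}
Let $A_j=\{i:u_i<\varepsilon_j\}$, and suppose that $A_j\ne\emptyset$ with $j<I$. Since $\varepsilon_j<a_*$, the set $A_j$ is not a siphon. So some reaction has one complex $y$ avoiding $A_j$ and the other, $y'$, meeting it. Then $u^{y/2}\ge\varepsilon_j^{p/2}$ and $|u^{y/2}-u^{y'/2}|\le\varepsilon_j^{p/2}/2$, whence $u^{y'}\ge\varepsilon_j^p/4$. Every $i$ in the support of $y'$ therefore satisfies
\[
u_i^{y_i'}\ge\frac{\varepsilon_j^p}{4K^p}\ge\varepsilon_j^{2p}=\varepsilon_{j+1}.
\]
As $y_i'\ge1$, we get $u_i\ge\varepsilon_{j+1}$. Thus $A_{j+1}\subsetneq A_j$, and so $A_I=\emptyset$.

\smallskip\noindent\textbf{Step 2 (Use of the conservation laws).}
Let $\ell$ be the orthogonal projection of $(\log u_i)_i$ onto $S$. Since all $u_i\ge\varepsilon$, the mean value theorem gives
\[
\cG(c)\ge\tfrac14\kappa_{\min}\varepsilon^p\sum_r\big((\beta^r-\alpha^r)\cdot\ell\big)^2\ge\tfrac14\kappa_{\min}\varepsilon^p\sigma|\ell|^2 .
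\]
By \eqref{elem} and $c-c_\infty\in S$, the entropy $\cE=\cE(c|c_\infty)$ satisfies $\cE\le(c-c_\infty)\cdot\ell$ and $|c-c_\infty|^2\le2Kc_{\max}\cE$. Hence $\cE\le2Kc_{\max}|\ell|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Write $\cD=\cD_D+\cD_R$ for the two sums in $\cD$, and let $\cE_1=\sum_i\int c_i\log(c_i/\overline{c_i})$. Then $\cE(c|c_\infty)=\cE_1+\cE(\overline c|c_\infty)$ and $\cD_D\ge d_{\min}C_{LSI}\cE_1$. Put $v_i=\sqrt{u_i}$ and $\hat v_i=\sqrt{\overline{u_i}}$. By \eqref{elem}, $\int|v-\hat v|^2\le\cE_1/c_{\min}$.

The set where $\max_iu_i\le2IK$ has measure at least $1/2$, by Markov's inequality. On this set, $|v^y-\hat v^y|\le p(2IK)^{p/2}|v-\hat v|$ for every complex $y$, so
\[
(\hat v^{\alpha^r}-\hat v^{\beta^r})^2\le3(v^{\alpha^r}-v^{\beta^r})^2+6p^2(2IK)^p|v-\hat v|^2 .
\]
Integrating over this set and summing gives $\cG(\overline c)\le\frac32\cD_R+K_1\cE_1$. Proposition \ref{finite} now yields
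\[
\cE(c|c_\infty)\le\Big(1+\frac{K_1}{\lambda_0}\Big)\cE_1+\frac3{2\lambda_0}\cD_R\le\frac{\cD(c)}\lambda.\qedhere
\]
\end{proof}

\begin{remark}[The double exponential is necessary]\label{double}
For $I\ge3$ consider, with all rate constants equal to one,
\[
\emptyset\leftrightharpoons\mathcal C_1+\mathcal C_I,\qquad 2\mathcal C_j\leftrightharpoons\mathcal C_{j+1}\quad(j\le I-2),\qquad\mathcal C_{I-1}\leftrightharpoons\mathcal C_{I-1}+\mathcal C_I .
\]
Here $c_\infty=(1,\dots,1)$, $S=\mathbb R^I$, $p=2$, and there are no siphons. The constant state $c_I=2$, $c_j=2^{-2^{j-1}}$ for $j<I$, balances all reactions except the last. It shows that for $K=2$ every admissible constant satisfies $\lambda\le2^{1-2^{I-2}}$.
\end{remark}

\section{The molecular system - Proof of Theorem \ref{T2}}\label{S3}

For large $N$, the class of $z^N/N$ contains a positive detailed balance equilibrium $c^N$, and $c^N\to c_\infty$. This follows from the inverse function theorem, since the vectors $(c_{i,\infty}e^{a_i})_i$ with $a\perp S$ are such equilibria. Replacing $c_\infty$ by $c^N$ does not change $\mu$. By \textbf{(A3)}, these classes lie in a fixed bounded set. Under \textbf{(A2)}, compactness shows that their constants $a_*$ stay bounded below, so Proposition \ref{finite} applies to them with a uniform constant.

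\emph{In Sections \ref{S3} and \ref{S4} we write $c$ for $c^N$}, and $\kappa_r$, $u$, $\cG$, $\mathbb B$ refer to this equilibrium. The number $N$ is always large, and $C$ denotes constants depending only on $n$, $\mathbb D$, the network and $c_\infty$, unless an index shows otherwise. We fix an integer $M_0$ with $|z|_1\le M_0N/2$ on $\Gamma_N$.

Let $P$ be the law of independent Poisson variables $\zeta_{x,i}$ with means $c_i$, so that $\mu=P(\cdot|\cX_N)$. The set $\Gamma_N$ contains a point at bounded distance from $Nc$. Hence $P(\cX_N)\ge N^{-C}$, and
\begin{equation}\label{poly}
\mu\le N^CP .
\end{equation}
We extend functions on $\cX_N$ by zero and write $\E'=\E_P/P(\cX_N)$. The configuration with molecules $y\in\mathbb N_0^I$ at $x$, and no others, is denoted by $y\delta_x$. The identity
\begin{equation}\label{mecke}
P(\zeta+y\delta_x)\,(\zeta_x+y)_y=c^yP(\zeta)
\end{equation}
gives reversibility, and shows that $\cQ=\cQ_\infty$, where
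\begin{align*}
\cQ_D(F)&=\sum_id_ic_iL^2\sum_{x\sim x'}\E'\big(F(\zeta+e_i\delta_x)-F(\zeta+e_i\delta_{x'})\big)^2,\\
\cQ_M(F)&=\cQ_D(F)+\sum_r\kappa_r\sum_x\E'\Big[\one_{|\zeta_x|_1\le M}\big(F(\zeta+\alpha^r\delta_x)-F(\zeta+\beta^r\delta_x)\big)^2\Big].
\end{align*}
For finite $M$, this is the Dirichlet form of the \emph{truncated dynamics} $\cL_M$, in which a reaction is allowed only if at most $M$ other molecules occupy its site. It is also reversible for $\mu$, and along it
\begin{equation}\label{diss}
-\frac d{dt}H(f_t)\ge4\cQ_M(\sqrt{f_t}),\qquad \|f_t\|_\infty\le\|f_0\|_\infty\qquad(M\le\infty).
\end{equation}

\begin{lemma}[Diffusion inside blocks]\label{blocks}
Partition $\Lambda$ into boxes $B$ with sides at most $\ell$, and let $Z=(Z_B)_B$ with $Z_B=\sum_{x\in B}\eta_x$. Then $\E_\mu\Ent_\mu(F^2|Z)\le C(\ell/L)^2\cQ_D(F)$.
\end{lemma}
\begin{proof}
Given $Z$, the molecules can be labelled so that their positions are independent and uniform in their boxes. Apply \eqref{box} to each molecule and sum.
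\end{proof}

We next treat the total molecule numbers. Let $P_N$ be the law of $z(\zeta)$ under $P$, let $\overline\mu=P_N(\cdot|\Gamma_N)$, and define the Dirichlet form of the well-mixed reactor by
\[
\overline\cQ(g)=N\sum_r\kappa_r\sum_{w\in\mathbb N_0^I}\frac{P_N(w)}{P_N(\Gamma_N)}\big(g(w+\alpha^r)-g(w+\beta^r)\big)^2 .
\]

\begin{proposition}[The well-mixed reactor]\label{CME}
Under \textbf{(A1)}--\textbf{(A3)}, $\Ent_{\overline\mu}(g^2)\le C\,\overline\cQ(g)$.
\end{proposition}
\begin{proof}
Let $s=\dim S$ and $\omega(z)=|z-Nc|^2/N$. Call $z\in\Gamma_N$ a \emph{bulk point} if $z_i\ge Nc_i/2$ for all $i$. Outside the bulk, $\omega\ge N/C$. By Stirling's formula and \eqref{elem}, $N^{I/2}P_N(z)$ lies between $C^{-1}e^{-C\omega}$ and $Ce^{-\omega/C}$ on $\Gamma_N$. Summation over a lattice of rank $s$ gives
\begin{equation}\label{gauss}
C^{-1}N^{-s/2}e^{-C\omega}\le\overline\mu\le CN^{-s/2}e^{-\omega/C}.
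\end{equation}

\noindent\textbf{Step 1 (The macroscopic dissipation as a potential).}
Put $\varphi=g\sqrt{\overline\mu}$ and $b_y(z)=\big((z)_y/(Nc)^y\big)^{1/2}$. Then
\[
\overline\cQ(g)=N\sum_r\kappa_r\sum_w\big((b_{\alpha^r}\varphi)(w+\alpha^r)-(b_{\beta^r}\varphi)(w+\beta^r)\big)^2 .
\]
We apply to each term the identity
\[
(b\varphi-b'\varphi')^2=bb'(\varphi-\varphi')^2+b(b-b')\varphi^2+b'(b'-b)\varphi'^2 .
\]
The last two parts add up to $\sum_zV(z)\varphi(z)^2$, where
\[
V(z)=N\sum_r\kappa_r\sum_{(y,y')}b_y(z)\big(b_y(z)-b_{y'}(z-y+y')\big).
\]
Here $(y,y')$ runs over $(\alpha^r,\beta^r)$ and $(\beta^r,\alpha^r)$, and a term is zero unless $z\ge y$.

Let $u_i=z_i/(Nc_i)$. For $z'$ at bounded distance from $z$ we have $b_y(z')^2=u^y+O(1/N)$. Hence $b_y(z')=u^{y/2}+O(N^{-1/2})$, and the error is $O(1/N)$ if $z$ is a bulk point. So $V(z)=N\cG(z/N)+O(\sqrt N)$ everywhere, with error $O(1)$ in the bulk. Proposition \ref{finite} gives $N\cG(z/N)\ge\omega/C$, and therefore $V\ge\omega/C-C$ on all of $\Gamma_N$.

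Let $T(\varphi)$ be $N$ times the sum of $(\varphi(z)-\varphi(z'))^2$ over pairs of bulk points which differ by a vector $\beta^r-\alpha^r$. For these pairs $bb'\ge1/C$. We conclude that
\begin{equation}\label{hardy}
T(\varphi)+\sum_z\omega\varphi^2\le C_1\Big(\overline\cQ(g)+\sum_z\varphi^2\Big).
\end{equation}

\noindent\textbf{Step 2 (A defective inequality).}
Identify $z^N+\mathbb L$ with $\mathbb Z^s$ through a basis of $\mathbb L$. Each basis vector is a fixed finite sum of vectors $\pm(\beta^r-\alpha^r)$, so each edge of $\mathbb Z^s$ can be replaced by a path of reactions of bounded length. Tile $\mathbb Z^s$ by cubes of side $\lceil\sqrt N\rceil$. Call a cube \emph{central} if it meets $\{|z-Nc|\le c_{\min}N/4\}$. Central cubes, and the paths replacing their edges, lie in the bulk.

Normalise $\sum\varphi^2=1$. On a central cube of mass $\sum_\square\varphi^2\le1$, inequality \eqref{box} gives
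\[
\sum_\square\varphi^2\log(N^{s/2}\varphi^2)\le CN\sum_{z\sim z'\text{ in }\square}(\varphi(z)-\varphi(z'))^2 .
\]
The right hand sides add up to at most $CT(\varphi)$. Outside the central cubes, $\log(N^{s/2}\varphi^2)\le\frac s2\log N\le C\omega$. With \eqref{gauss} and \eqref{hardy}, we find
\[
\Ent_{\overline\mu}(g^2)=\sum\varphi^2\log\frac{\varphi^2}{\overline\mu}\le C\Big(T(\varphi)+\sum\omega\varphi^2+1\Big)\le C(\overline\cQ(g)+1).
\]
By homogeneity, $\Ent_{\overline\mu}(g^2)\le C(\overline\cQ(g)+\E_{\overline\mu}g^2)$ for all $g$.

\smallskip\noindent\textbf{Step 3 (Removal of the defect).}
Choose a cube $\square_0$ of side at most $C\sqrt N$ containing $\{\omega\le2C_1\}$. By \eqref{hardy},
\[
\E_{\overline\mu}g^2\le2\E_{\overline\mu}[g^2\one_{\square_0}]+\overline\cQ(g).
\]
Subtract from $g$ its arithmetic mean over $\square_0$. Within bounded distance of $\square_0$, both $\overline\mu$ and the weights $P_N(w)/P_N(\Gamma_N)$ are comparable to $N^{-s/2}$. So \eqref{box} and the paths of Step 2 give $\E_{\overline\mu}[g^2\one_{\square_0}]\le C\overline\cQ(g)$. Hence $\Var_{\overline\mu}(g)\le C\overline\cQ(g)$. Rothaus' lemma and Step 2 finish the proof.
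\end{proof}

Reactions take place only between molecules on the same site. The next lemma shows that this costs no more than a constant factor.

\begin{lemma}[Local reactions control well-mixed reactions]\label{local}
If $g=\E_\mu[F^2|z]^{1/2}$, then $\overline\cQ(g)\le C\cQ_{M_0}(F)$.
\end{lemma}
\begin{proof}
Let $\xi_y$ consist of the molecules $y$, placed independently and uniformly in $\Lambda$. We include the average over $\xi_y$ in $\E_P$ and $\E'$. Then $g(w+y)^2=\E_P[F(\zeta+\xi_y)^2|z(\zeta)=w]$, and the triangle inequality in $L^2$ gives
\[
\overline\cQ(g)\le N\sum_r\kappa_r\E'\big(F(\zeta+\xi_{\alpha^r})-F(\zeta+\xi_{\beta^r})\big)^2 .
\]
Every $\zeta$ which contributes has at most $M_0N/2$ molecules. We may therefore replace the factor $N$ by $2\sum_x\one_{|\zeta_x|_1\le M_0}$ inside the expectation.

For each $x$, move the reactants to $x$ one at a time, let them react, and move the products away one at a time. This takes at most $2p+1$ steps. After the Cauchy-Schwarz inequality, the reaction steps are bounded by $C\cQ_{M_0}(F)$. Each other step gives a term
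\begin{equation}\label{move}
\frac1N\sum_{x,x'}\E'\Big[\one_{|\zeta_x|_1\le M_0}\big(F(\zeta'+e_i\delta_{x'})-F(\zeta'+e_i\delta_x)\big)^2\Big],\qquad\zeta'=\zeta+y\delta_x+\xi_{y'},
\end{equation}
with $|y|_1+|y'|_1<p$.

By \eqref{mecke}, the law of $\zeta+y\delta_x$ restricted to $\{|\zeta_x|_1\le M_0\}$ is at most $CP$. Adding a uniformly placed molecule of $\mathcal C_j$ multiplies such a bound by $z_j/(Nc_j)$, where $z_j$ is the resulting number of these molecules. This factor is at most $C$ on the configurations which contribute. So we may replace $\zeta'$ by $\zeta$ in \eqref{move} and drop the indicator, at the price of a constant. The variance bound in \eqref{box} then bounds \eqref{move} by $C\cQ_D(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
i) We have $\Ent_\mu(F^2)=\E_\mu\Ent_\mu(F^2|z)+\Ent_{\overline\mu}(g^2)$. Lemma \ref{blocks} with one block bounds the first term. Proposition \ref{CME} and Lemma \ref{local} bound the second. Thus
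\begin{equation}\label{LSIM}
\Ent_\mu(F^2)\le C_*\cQ_M(F)\qquad\text{for all }M_0\le M\le\infty .
\end{equation}
The entropy decay follows from \eqref{diss}.

ii) Let $a$ be a smooth positive profile with $\overline a\in\cP$. Put $a_x=a(x/L)+o(1)$, where the correction is a constant vector chosen so that $\overline a^N=N^{-1}\sum_xa_x\in c+S$. Let $P^a$ be the Poisson law with means $a_x$, and let $f$ be the density of $P^a(\cdot|\cX_N)$ with respect to $\mu$.

As before, $P^a(\cX_N)\ge N^{-C_a}$. Hence $z/N\to\overline a$ in probability under $f\mu$. Given $z$, the molecules of $\mathcal C_i$ are independent with law proportional to $a_{x,i}$. With $u_{x,i}=a_{x,i}/c_i$,
\[
\log f=\sum_x\big(\eta_x\cdot\log u_x-|a_x|_1+|c|_1\big)+O(\log N),
\]
and so $H(f)/N\to\cE(a|c_\infty)$. By \eqref{mecke}, the $r$-th reaction at $x$ contributes
\[
\kappa_r(u_x^{\alpha^r}-u_x^{\beta^r})\log\frac{u_x^{\alpha^r}}{u_x^{\beta^r}}\cdot\frac{P^a(z+\alpha^r\in\Gamma_N)}{P^a(z\in\Gamma_N)}
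\]
to the dissipation $-\E_\mu[\cL f\log f]$. The last ratio equals $\E_{f\mu}[(z)_{\alpha^r}]/(N\overline a^N)^{\alpha^r}$, which tends to $1$. Likewise, the jumps of $\mathcal C_i$ along $x\sim x'$ contribute $(1+o(1))d_iL^2(a_{x,i}-a_{x',i})\log(a_{x,i}/a_{x',i})$. So the dissipation divided by $N$ tends to $\cD(a)$. Differentiating the assumed decay at $t=0$ gives $\cD(a)\ge\lambda\cE(a|c_\infty)$.

If \textbf{(A2)} fails, take $c^*$ as in Lemma \ref{siphon}(c), and let $a=c^*+t(c_\infty-c^*)$ with $t\downarrow0$. For each reaction, either the two monomials have the same positive limit, or both lie between $t^p$ and $Ct$. Hence $\cD(a)\to0$, whereas $\cE(a|c_\infty)\to\cE(c^*|c_\infty)>0$. This is a contradiction.
\end{proof}

\section{The sharp equilibration time - Proof of Theorem \ref{T3}}\label{S4}

We assume \textbf{(A1)}--\textbf{(A3)}, and write $\E_f$ and $\Prob_f$ for expectation and probability under $f\mu$. The main step is Proposition \ref{sharp}. It improves $C_*$ to the sharp value $2/\gamma$, up to an additive error of order $\log N$, for densities bounded by $e^{\varepsilon N}$. The class of such densities is preserved by the dynamics, and every initial law is close to it after time $O(\log\log N)$.

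\subsection{Linearisation}
Equip $(\mathbb R^I)^\Lambda$ with $\langle\phi,\phi'\rangle=\sum_{x,i}\phi_{x,i}\phi'_{x,i}/c_i$ and the associated norm $\|\cdot\|$. The Laplacian $(\Delta_L\phi)_x=L^2\sum_{x':x'\sim x}(\phi_{x'}-\phi_x)$ has the eigenfunctions $\prod_j\cos(\pi k_j(x_j-\frac12)/L)$, $k\in\{0,\dots,L-1\}^n$. Its eigenvalues are $-\nu_k$, where
\[
\nu_k=4L^2\sum_j\sin^2(\pi k_j/2L)\ge4|k|^2 .
\]

Let $M_0\le M<\infty$. The truncated dynamics has the drift $\cL_M\eta_x=\mathbb D(\Delta_L\eta)_x+\mathbf R_M(\eta_x)$, where $|\mathbf R_M|\le CM^p$. By \eqref{mecke}, the mean of $\mathbf R_M$ under the Poisson law of mean $a\in[0,\infty)^I$ is $\theta_M(a)\mathbf R(a)$. Here $\theta_M(a)$ is the probability that a Poisson variable of mean $|a|_1$ is at most $M$. Define
\[
\mathbb A=-\mathbb D\Delta_L+\theta_M(c)\mathbb B,\qquad w(k)=\mathbf R_M(k)+\theta_M(c)\mathbb B(k-c).
\]
The derivatives of $\theta_M$ are bounded uniformly in $M$. Hence
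\begin{equation}\label{quad}
|\E_{{\rm Poisson}(a)}w|\le C|a-c|^2\qquad\text{for }|a-c|\le1 .
\end{equation}

The symmetric operator $\mathbb A$ preserves $\mathcal H_0=\{\phi:\sum_x\phi_x\in S\}$, and $\eta-c\in\mathcal H_0$ for $\eta\in\cX_N$. The space $\mathcal H_0$ has an orthonormal eigenbasis $\phi_j$, each element being a cosine times a vector, with $|\phi_{j,x}|\le CN^{-1/2}$. Call the eigenvalues $\gamma_j$. The smallest one is attained at $k=0$ or $k=(1,0,\dots,0)$, and tends to $\gamma$ as $L,M\to\infty$. We have
\begin{equation}\label{mode}
\cL_MY_j=-\gamma_jY_j+\rho_j,\qquad Y_j=\langle\phi_j,\eta-c\rangle,\qquad\rho_j=\big\langle\phi_j,(w(\eta_x))_x\big\rangle .
\end{equation}

\subsection{Preliminary estimates}
For an integer $1\le q\le N^{1/(2n+4)}$, cut each side of $\Lambda$ into $q$ intervals whose lengths differ by at most one. For the resulting blocks $B$, put
\[
a_B=\frac{Z_B}{|B|},\qquad\Psi_q=\sum_B|B|\,\cE(a_B|c),\qquad G_q=\big\{|a_B-c|\le1/q\text{ for all }B\big\}.
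\]

\begin{lemma}[Entropy of the block averages]\label{coarse}
Every density $f$ satisfies
\[
\E_f\Psi_q-Cq^n\log N\le H(f)\le\E_f\Psi_q+Cq^{-2}\cQ_D(\sqrt f)+Cq^n\log N .
\]
Moreover, there is $\varepsilon_0>0$, independent of $q$, such that $f\le\exp(\varepsilon_0Nq^{-n-2})$ implies $\Prob_f(G_q^c)\le e^{-\varepsilon_0\sqrt N}$.
\end{lemma}
\begin{proof}
The vector $Z$ takes at most $e^{Cq^n\log N}$ values. By Stirling's formula and $P(\cX_N)\ge N^{-C}$, each value has probability $\mu(Z)=\exp(-\Psi_q+O(q^n\log N))$. Now $\Ent_\mu(\E_\mu[f|Z])$ equals $\E_f[-\log\mu(Z)]$ minus the Shannon entropy of $Z$ under $f\mu$. So it equals $\E_f\Psi_q+O(q^n\log N)$, and Lemma \ref{blocks} gives the first claim.

On $G_q^c$ we have $\Psi_q\ge Nq^{-n-2}/C$. The second claim follows by summing over the values of $Z$, since $Nq^{-n-2}\ge\sqrt N$ and $q^n\log N=o(Nq^{-n-2})$.
\end{proof}

\begin{lemma}[Additive statistics]\label{additive}
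Fix $b,\tau,t>0$. Let $X=N^{-1/2}\sum_x\psi_x(\eta_x)$, where $\E_P\psi_x=0$, $|\psi_x(k)|\le b(1+|k|_1)$ and $\E_PX^2\le\tau^2$. There is $\varepsilon=\varepsilon(b,\tau,t)>0$ such that, for large $N$ and all densities $f\le e^{\varepsilon N}$,
\[
\Prob_f(|X|\ge t\sqrt N)\le e^{-\varepsilon N},\qquad\E_fX^2\le C\tau^2(H(f)+\log N),
\]
with $C$ independent of $b,\tau,t$.
\end{lemma}
\begin{proof}
For $|s|\le1$ we have $\log\E_Pe^{s\psi_x}\le\frac12s^2\E_P\psi_x^2+C_b|s|^3$. Chernoff's bound gives $t_0(b,\tau)>0$ such that $P(|X|\ge r)\le2e^{-r^2/4\tau^2}$ for $0\le r\le t_0\sqrt N$. We may assume $t\le t_0$. By \eqref{poly}, the first claim holds with $\varepsilon=t^2/9\tau^2$.

For the second claim, apply the entropy inequality to $X^2\one_{|X|\le t\sqrt N}/8\tau^2$, whose exponential has $\mu$-mean at most $3N^C$. On the remaining event, use $X^2\le Cb^2N$ and the first claim.
\end{proof}

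\begin{lemma}[A Boltzmann-Gibbs estimate]\label{BG}
If $M_0\le M<\infty$ and $f\le\exp(\varepsilon_0Nq^{-n-2})$, then, for every $j$,
\[
\E_f\rho_j^2\le CM^{2p}\big(q^{-2}\cQ_M(\sqrt f)+q^n\log N\big).
\]
\end{lemma}
\begin{proof}
Let $\overline\rho=\E_\mu[\rho_j|Z]$. Given $Z$, there are at most $CN$ independent molecules, and moving one of them changes $\rho_j$ by at most $CM^pN^{-1/2}$. Bounded differences, the entropy inequality conditionally on $Z$, and Lemma \ref{blocks} give
\[
\E_f(\rho_j-\overline\rho)^2\le CM^{2p}\big(q^{-2}\cQ_D(\sqrt f)+1\big).
\]

Given $Z$, the components of $\eta_x$, $x\in B$, are independent binomial variables with means $a_{B,i}$. On $G_q$, their law is within total variation distance $C/|B|$ of the Poisson law with the same mean. The linear part of $w$ has the same expectation under both laws. So \eqref{quad} gives, on $G_q$,
\[
|\overline\rho|\le CM^pN^{-1/2}\Big(\sum_B|B||a_B-c|^2+q^n\Big).
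\]
On $G_q$, the sum is bounded both by $Nq^{-2}$ and by $C\Psi_q$. Hence $\overline\rho^2\le CM^{2p}(q^{-2}\Psi_q+1)$ there. By Lemma \ref{coarse} and \eqref{LSIM}, $\E_f\Psi_q\le C\cQ_M(\sqrt f)+Cq^n\log N$. On $G_q^c$ we use $\overline\rho^2\le CM^{2p}N$ and the second part of Lemma \ref{coarse}.
\end{proof}

\subsection{The EED estimate with the sharp constant}

\begin{proposition}\label{sharp}
For every $\delta\in(0,\gamma)$ there are $M_\delta,\varepsilon_\delta,C_\delta>0$ such that, for large $N$ and all densities $f\le e^{\varepsilon_\delta N}$,
\[
(\gamma-\delta)H(f)\le2\cQ_{M_\delta}(\sqrt f)+C_\delta\log N .
\]
Consequently, if $M_\delta\le M\le\infty$ and $f_0\le e^{\varepsilon_\delta N}$, the dynamics $\cL_M$ satisfies
\begin{equation}\label{decay}
H(f_t)\le e^{-2(\gamma-\delta)t}H(f_0)+C_\delta\log N .
\end{equation}
\end{proposition}
\begin{proof}
Let $\vartheta>0$ be small, and fix $M\ge M_0$ such that all $\gamma_j\ge\gamma-\vartheta$ for large $L$. We shall choose integers $q$, $J$, $q'$ in this order, depending only on $\vartheta$. Finally we take $\varepsilon>0$ so small that the finitely many applications of Lemmas \ref{coarse}--\ref{BG} below are valid for $f\le e^{\varepsilon N}$. Write $Q=\cQ_M(\sqrt f)$ and $H=H(f)$, so that $H\le C_*Q$.

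Let $\Pi$ be the orthogonal projection onto the cosines with $\max_lk_l\le J$. Let $Y=(Y_j)$ and $\rho=(\rho_j)$ collect the corresponding modes. Then $|Y|=\|\Pi(\eta-c)\|$.

\smallskip\noindent\textbf{Step 1 (The entropy is carried by finitely many modes).}
Let $P_q$ be the orthogonal projection given by averaging over blocks. Take $q\ge1/\vartheta$ so large that $\Psi_q\le\frac12(1+\vartheta)\|P_q(\eta-c)\|^2$ on $G_q$. Since $\Psi_q\le CN$ everywhere, Lemma \ref{coarse} gives
\[
H\le\tfrac12(1+\vartheta)\E_f\|P_q(\eta-c)\|^2+C\vartheta Q+C_\vartheta\log N .
\]
The functions $\chi_{B,i}=(c_i/|B|)^{1/2}\one_Be_i$ form an orthonormal basis of the range of $P_q$. Therefore
\[
\|P_q(\eta-c)\|^2\le(1+\vartheta)|Y|^2+(1+\vartheta^{-1})\sum_{B,i}\big\langle(1-\Pi)\chi_{B,i},\eta-c\big\rangle^2 .
\]
For $1\le k<L$, the sum of $\cos(\pi k(x-\frac12)/L)$ over an interval is at most $L/k$ in modulus. Hence $\|(1-\Pi)\chi_{B,i}\|^2\le C_q/J$. Also $|(1-\Pi)\chi_{B,i}|\le C_{q,J}N^{-1/2}$ pointwise. By Lemma \ref{additive}, each of the last squares has $\E_f$-mean at most $C_qJ^{-1}(H+\log N)$. Taking $J$ large, we obtain
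\begin{equation}\label{st1}
H\le\tfrac12(1+C\vartheta)\E_f|Y|^2+C\vartheta Q+C_\vartheta\log N .
\end{equation}

\noindent\textbf{Step 2 (The dissipation controls these modes).}
For real $b$ and $F,F'\ge0$,
\[
(F-F')^2\ge b(F^2-F'^2)-\tfrac12b^2(F^2+F'^2).
\]
Apply this to $F=\sqrt f$ along each transition, with $b$ the corresponding difference of a function $\Phi$. Summing and using reversibility gives
\begin{equation}\label{var}
Q\ge\E_f\Big[-\cL_M\Phi-\tfrac12\sum{\rm rate}\cdot(\nabla\Phi)^2\Big].
\end{equation}
Here the sum runs over the transitions out of $\eta$, and $\nabla$ denotes the increment.

We choose $\Phi=\frac14|Y|^2$, and let $\Theta_{jl}=\frac12\sum{\rm rate}\cdot\nabla Y_j\nabla Y_l$. The reaction rates are at most $CM^p$, and $|\phi_{j,x}-\phi_{j,x'}|\le CJL^{-1}N^{-1/2}$ for $x\sim x'$. Thus $\Theta_{jl}=N^{-1}\sum_x\psi_x(\eta_x)$ with $|\psi_x(k)|\le C_\vartheta(1+|k|_1)$. In particular, $|\Theta|\le C_\vartheta$ on $\cX_N$. By \eqref{mecke},
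\[
\E_P\Theta_{jl}=\langle\phi_j,\mathbb A\phi_l\rangle=\gamma_j\delta_{jl}.
\]
Lemma \ref{additive} shows that $\Theta-\mathrm{diag}(\gamma_j)$ has operator norm at most $\vartheta$, except on an event of exponentially small $\Prob_f$-probability.

We have $\nabla\Phi=\frac12Y\cdot\nabla Y+\frac14|\nabla Y|^2$, with $|Y|\le C_\vartheta\sqrt N$ and $|\nabla Y|\le C_\vartheta/\sqrt N$. By \eqref{mode}, the bracket in \eqref{var} equals
\[
\tfrac12\sum_j\gamma_jY_j^2-\tfrac12Y\cdot\rho-\tfrac14Y\cdot\Theta Y+O_\vartheta(1).
\]
It follows that
\[
Q\ge\tfrac14(\gamma-C\vartheta)\E_f|Y|^2-\vartheta^{-1}\E_f|\rho|^2-C_\vartheta .
\]
Lemma \ref{BG}, with a sufficiently large number $q'$ of intervals, gives $\E_f|\rho|^2\le\vartheta^2Q+C_\vartheta\log N$. Hence
\begin{equation}\label{st2}
(\gamma-C\vartheta)\E_f|Y|^2\le4(1+\vartheta)Q+C_\vartheta\log N .
\end{equation}

Together, \eqref{st1} and \eqref{st2} give $H\le(2/\gamma+C\vartheta)Q+C_\vartheta\log N$. This is the first claim if $\vartheta$ is small. Since $\cQ_M$ increases with $M$, \eqref{decay} follows from \eqref{diss} and Gronwall's lemma.
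\end{proof}

\subsection{The upper bound}
Fix $\delta\in(0,\gamma)$ and any initial configuration. Since $\min\mu\ge e^{-CN\log N}$, the initial entropy is at most $CN\log N$. By Theorem \ref{T2}, at a time $t_1=C\log\log N$ the density $f$ satisfies $H(f)\le N/\log N$. As $\E_f(\log f)_+\le H(f)+1$, we get
\[
\Prob_f\big(f>\tfrac12e^{\varepsilon_\delta N}\big)\le\frac{H(f)+1}{\varepsilon_\delta N-1}\to0 .
\]
Conditioning on the complementary event changes the law by $o(1)$ in total variation, at time $t_1$ and hence at all later times. The new density is at most $e^{\varepsilon_\delta N}$, so its entropy is at most $\varepsilon_\delta N$.

By \eqref{decay}, after a further time $\log N/(2(\gamma-\delta))$ the entropy is at most $C_\delta\log N$. By Theorem \ref{T2}, after another $C\log\log N$ it is $o(1)$. All bounds are uniform in the initial configuration. Pinsker's inequality and $\delta\to0$ give
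\[
\limsup_{L\to\infty}\frac{t_{\rm mix}(\varepsilon)}{\log N}\le\frac1{2\gamma}.
\]

\subsection{The lower bound}
Fix $b\in(0,1)$ and let $M=\lceil\log^2N\rceil$. Let $\gamma_N$ be the smallest eigenvalue of $\mathbb A$ on $\mathcal H_0$, so that $\gamma_N\to\gamma$. Its eigenvector is $\phi_x=N^{-1/2}e(x)v$, where either $e=1$ and $v\in S$, or $e(x)=\sqrt2\cos(\pi(x_1-\frac12)/L)$. Let $Y$ and $\rho$ be the associated scalar functions in \eqref{mode}, and put
\[
T=\frac{(1-b)\log N}{2\gamma_N},\qquad A_N=N^{1/2-b/4}.
\]

\noindent\textbf{Step 1 (The initial law).}
Let $B_+=\{x_1\le L/2\}$ and $B_-=\Lambda\setminus B_+$. Put $s_+=1$. Put $s_-=1$ if $e=1$, and $s_-=-|B_+|/|B_-|$ otherwise. In both cases, the two vectors $|B_\pm|(c+N^{-b/4}s_\pm v)$ add up to a point of $Nc+S$. Choose integer vectors $Z_\pm$ at bounded distance from them, with $Z_++Z_-\in\Gamma_N$.

Let $f_0\mu$ be $\mu$ conditioned on having the molecule numbers $Z_\pm$ in $B_\pm$. Stirling's formula gives $f_0\le e^{CA_N^2}$. The molecules are independent under this law, so
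\begin{equation}\label{init}
\E_{f_0}Y\ge A_N/C,\qquad\Var_{f_0}Y\le C .
\end{equation}
We run the truncated dynamics $\cL_M$ from this law.

\smallskip\noindent\textbf{Step 2 (The truncation is never felt).}
We claim that
\begin{equation}\label{occ}
\E\,2^{|\eta_x(t)|_1}\le C\qquad\text{for all }x\in\Lambda,\ t\ge0 .
\end{equation}
Let $v_i(s,x')$ be the probability that a walk with generator $d_i\Delta_L$ goes from $x'$ to $x$ in time $t-s$. By symmetry, $\sum_{x'}v_i(s,x')=1$. Put
\[
U(s,\eta)=\prod_{x',i}(1+v_i(s,x'))^{\eta_{x',i}} .
\]
The contribution of the jumps to $\cL_MU$ cancels $\partial_sU$. Reactions at $x'$ occur at rate at most $CM^p$, and multiply $U$ by at most $1+C\sum_iv_i(s,x')$. Therefore $(\partial_s+\cL_M)U\le CM^pU$. With $\tau=M^{-p}$ and $s=(t-\tau)_+$, we obtain
\[
\E\,2^{|\eta_x(t)|_1}\le C\,\E\,U(s,\eta(s)).
\]

If $t\le\tau$, then $s=0$. By independence, the last expectation is at most $(1+C/N)^{CN}\le C$.

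If $t>\tau$, the cosine expansion and $\nu_k\ge4|k|^2$ give $v_i(s,\cdot)\le C/j$, where $j=N\tau^{n/2}$. With $X=\sum_{x',i}v_i(s,x')\eta_{x',i}$, we then have $\E_Pe^{jX}\le e^{Cj}$. Jensen's inequality, \eqref{poly} and \eqref{diss} give
\[
\E\,U(s,\eta(s))\le\E_{f_s}e^X\le\big(e^{CA_N^2}N^Ce^{Cj}\big)^{1/j}\le C,
\]
because $A_N^2=o(j)$. This proves \eqref{occ}.

At each fixed time, the probability that some site holds more than $M-p$ molecules is thus at most $CN2^{-M}$. The total transition rate is at most $N^C$. So the expected number of transitions out of such configurations before time $T$ is at most $TN^C2^{-M}\to0$. A transition adds at most $p$ molecules to a site. Hence, with probability tending to one, no site holds more than $M$ molecules before time $T$. The truncated and the original process can be coupled to agree on that event.

\smallskip\noindent\textbf{Step 3 (The slowest mode survives).}
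By \eqref{mode},
\[
e^{\gamma_NT}Y(T)=Y(0)+\int_0^Te^{\gamma_Ns}\rho(s)\,ds+\int_0^Te^{\gamma_Ns}\,dm_s,
\]
where $m$ is a martingale with $d\langle m\rangle_s\le CM^p\,ds$. The last term has $L^2$-norm at most $CM^{p/2}N^{(1-b)/2}=o(A_N)$.

For the middle term, let $q=\lfloor N^{b/(4n+8)}\rfloor$. Then $A_N^2=o(Nq^{-n-2})$, so Lemma \ref{BG} applies to every $f_s$. By \eqref{diss}, $\int_l^{l+1}\cQ_M(\sqrt{f_s})\,ds\le H(f_l)/4$. Consequently
\[
\int_l^{l+1}\E|\rho(s)|\,ds\le CM^p\big(q^{-1}H(f_l)^{1/2}+(q^n\log N)^{1/2}\big).
\]
Fix $\delta>0$ so small that $e^{2\delta T}\le q^{1/2}$ for large $N$. By \eqref{decay}, $H(f_l)\le CA_N^2e^{-2(\gamma-\delta)l}+C_\delta\log N$. Since $\gamma_N\le\gamma+\delta$ for large $N$, summation over the integers $0\le l\le T$ gives
\[
\int_0^Te^{\gamma_Ns}\E|\rho(s)|\,ds\le(\log N)^C\big(q^{-1/2}A_N+q^{n/2}N^{(1-b)/2}\big)=o(A_N).
\]
Here we used $q^{n/2}\le N^{b/8}$.

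With \eqref{init}, it follows that $Y(T)\ge e^{-\gamma_NT}A_N/C=N^{b/4}/C$ with probability tending to one. By Step 2, the same holds for the original process. On the other hand, Lemma \ref{additive} with $f=1$ gives $\E_\mu Y^2\le C\log N$. So the total variation distance to $\mu$ at time $T$ tends to one. By convexity, this is also true for a suitable deterministic initial configuration. Hence
\[
\liminf_{L\to\infty}\frac{t_{\rm mix}(\varepsilon)}{\log N}\ge\frac{1-b}{2\gamma}.
\]
Letting $b\to0$ completes the proof of Theorem \ref{T3}. \qed

\section{Summary, further applications and open problems}\label{S5}

One finite dimensional inequality, Proposition \ref{finite}, governs both levels of description. For the equations, it gives an explicit EED constant. For the molecules, it bounds the potential in \eqref{hardy} from below and leads to a uniform logarithmic Sobolev inequality. That inequality brings every initial state into a regime where the linearised equations determine the equilibration time.

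\subsection{Further applications}
Theorems \ref{T2} and \ref{T3} cover the two families of \cite{FT17} with integer coefficients, namely the single reaction between disjoint sets of substances and the enzyme chain. For a single reaction, $\lambda_{\min}(\mathbb B|_S)=\kappa\sum_i(\beta_i-\alpha_i)^2/c_{i,\infty}$ in \eqref{gamma}.

Theorem \ref{T1} and Theorem \ref{T2} i) extend to complex balanced networks, with the decay rates halved. Replace each reaction $y\to y'$ of equilibrium flux $\kappa$ by a reversible pair of flux $\kappa/2$. A siphon of the new network defines a face of $\cP$ which is invariant for the original ODE. If that face is nonempty, Brouwer's theorem on a sublevel set of $\cE$ gives a boundary equilibrium. So \textbf{(A2)} passes to the new network. The reaction part of the original dissipation is at least $2\int_\Omega\cG(c)\,dx$ by \cite{DFT} and \eqref{elem}, while our proof used only $\cD_R\ge4\int_\Omega\cG(c)\,dx$. For the molecules, $\mu$ remains stationary \cite{ACK}, the two Dirichlet forms coincide, and \eqref{diss} holds with $2$ in place of $4$ \cite{DSC}.

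\subsection{Open problems}
\begin{itemize}
\item[1.] \emph{What is the best constant in \eqref{EED}?} Theorem \ref{T3} identifies the equilibration time, but not this constant. By Theorem \ref{T2} ii), the best molecular constants are asymptotically no larger than the best constant for smooth positive profiles. Do they converge to it?
\item[2.] \emph{What happens without detailed balance?} Proposition \ref{sharp} uses reversibility. For complex balanced networks, we expect Theorem \ref{T3} to hold with $\gamma$ the smallest real part of the linearised spectrum.
\item[3.] \emph{How wide is the cutoff window?} Our proof shows only that it is $o(\log N)$.
\item[4.] \emph{How do boundary equilibria affect the mixing time?} The uniform inequality then fails, and the growth of $t_{\rm mix}$ should depend on the structure of the siphons.
\end{itemize}

\end{document}
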